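\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\H}{{\mathbb H}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\genus}{{\sf g}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Rigidity of Surface Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the quasi-isometries of the braid groups of closed surfaces of genus at least two. With two or more strands, each of them agrees up to bounded error with an automorphism induced by a mapping class. Consequently these groups are quasi-isometrically rigid, and their coarse geometry remembers the genus and the number of strands.
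\end{abstract}
\maketitle

\section{Introduction and statement of the theorem}

Mapping class groups and Teichm\"uller spaces are known to be quasi-isometrically rigid. The coarse geometry of the normal subgroups of a mapping class group is far less understood. Here we prove rigidity for one classical family of them.

Let $S$ be a closed oriented surface of genus $\genus\geq2$, and let $\Sigma$ be $S$ with marked points $z_1,\dots,z_n$. The pure braid group $G=P_n(S)$ is the fundamental group of the space of ordered $n$--tuples of distinct points of $S$. It is the kernel of the forgetful map from the pure mapping class group of $\Sigma$ to $\Mod(S)$, so it is normal in the extended mapping class group $\Mod^\pm(\Sigma)$. It has finite index in the full braid group, which therefore has the same coarse geometry. Fix a word metric $d$ on $G$.

\begin{theorem}\label{Thm:Main}
Assume $\genus\geq2$ and $n\geq2$. For every $K$ there are a constant $C$ and a finite set $\calF\subset\Mod^\pm(\Sigma)$ with the following property. If $f\colon G\to G$ is a $K$--quasi-isometry, then there is $\Phi\in\calF$ such that, for all $x\in G$,
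\[
d\big(f(x),\,f(1)\,\Phi x\Phi^{-1}\big)\leq C.
\]
\end{theorem}

Here a \emph{$K$--quasi-isometric embedding} distorts distances by at most a factor $K$ and an additive error $K$. It is a \emph{$K$--quasi-isometry} if its image is also $K$--dense. Let $\QI(G)$ be the group of quasi-isometries of $G$ modulo bounded distance.

\begin{corollary}\label{Cor:Main}
Assume $\genus\geq2$ and $n\geq2$.
\begin{enumerate}
\item Conjugation defines an isomorphism $\Mod^\pm(\Sigma)\to\QI(G)$.
\item A finitely generated group quasi-isometric to $G$ has a finite index subgroup that maps, with finite kernel, onto a finite index subgroup of $G$.
\item Two groups in this family are quasi-isometric only if they have the same $\genus$ and the same $n$.
\end{enumerate}
\end{corollary}

The assumption $n\geq2$ is needed, since $P_1(S)$ is quasi-isometric to the hyperbolic plane $\H$. We do not treat braid groups of surfaces with punctures or boundary.

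\subsection*{History and related results}
Rigidity of mapping class groups is due to Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} and Hamenst\"adt \cite{Ha}. The case of one puncture was obtained earlier by Mosher and Whyte \cite{Mo}. Rigidity of the Teichm\"uller metric is due to Eskin--Masur--Rafi \cite{EMR} and to Bowditch \cite{Bo}. These theorems do not apply to $G$, which is exponentially distorted in $\Mod(\Sigma)$ \cite{BFP}.

The closest earlier result is that of Kida and Yamagata \cite{KY}, who showed that the abstract commensurator of $G$ is $\Mod^\pm(\Sigma)$. Theorem~\ref{Thm:Main} extends this from isomorphisms between finite index subgroups to all quasi-isometries. Brendle and Margalit \cite{BrM} computed commensurators of many other normal subgroups, and Chifan and Kida \cite{CK} proved orbit equivalence rigidity theorems for surface braid groups. As far as we know, $\QI(G)$ had not been determined for any $\genus\geq2$ and $n\geq2$.

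\subsection*{The main step}
A \emph{full disc} is an isotopy class of discs in $\Sigma$ containing all the marked points. The group $G$ acts transitively on full discs. Fix one, $D_0$, and for a full disc $D$ let
\[
Z_D=\{x\in G \mid xD_0=D\}.
\]
This is a coset of the stabilizer of $D_0$. It is quasi-isometric to the product of $\H$ with the braid group of the disc, so it contains copies of
\[
M=\H\times\R^{n-1}.
\]
Most of the work goes into showing that $G$ contains no other copies.

\begin{theorem}\label{Thm:Regions}
For every $\kappa$ there is $r$ such that the image of any $\kappa$--quasi-isometric embedding $M\to G$ lies within distance $r$ of $Z_D$, for some full disc $D$.
\end{theorem}

\subsection*{Outline of the proof}
The strategy is the one that Eskin, Masur and Rafi devised for Teichm\"uller space \cite{EMR}. They use differentiation to show that flats of maximal rank avoid the directions of lower rank. They split the map locally in the product regions that remain, continue the splitting from one ball to the next, and pin down points using geodesics whose ends are under control. We carry out each of these steps, with the sets $Z_D$ as the product regions.

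Section~\ref{Sec:Background} collects background. In Section~\ref{Sec:Flats} we show that a copy of $\R^n$ in $G$ can make linear progress in a subsurface of genus $\genus$ only if that subsurface is the complement of a full disc. Section~\ref{Sec:Splitting} contains the local splitting theorem.

Theorem~\ref{Thm:Regions} is proved in Section~\ref{Sec:Regions}. The dimension of $M$ equals the cohomological dimension of $G$, and we deduce that paths in $\pi_1(S)$ lift to any copy of $M$. The use of supports of top-dimensional cycles comes from Mosher--Whyte \cite{Mo}; see also \cite{BKS}. If a copy of $M$ is not near a single $Z_D$, then lifting and continuation produce a ray in it that contradicts Section~\ref{Sec:Flats}.

A quasi-isometry therefore permutes the sets $Z_D$. On each of them it induces a homeomorphism of the circle $\partial\H$ that preserves the lifts of simple closed geodesics. In Section~\ref{Sec:Simple} we show that such a homeomorphism comes from a mapping class. In Section~\ref{Sec:End} we show that these mapping classes fit together.

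\section{Background}\label{Sec:Background}

We refer to \cite{FM} for mapping class groups and braid groups. From now on $\genus\geq2$ and $n\geq2$. A constant is \emph{uniform}, and may be written $O(1)$, if it depends only on $\genus$, $n$, fixed choices such as base points, and the quasi-isometry constants at hand. A \emph{$\kappa$--path} is a sequence whose consecutive points are at most $\kappa$ apart.

\subsection{Braids and discs}
Let $S_*$ be $S$ with the single marked point $z_1$. Let $\Gamma<\Mod(S_*)$ be the point-pushing subgroup, which we identify with $\pi_1(S,z_1)$ and with an orbit in $\H$. Conjugation identifies $\Mod^\pm(S_*)$ with $\operatorname{Aut}(\Gamma)$. Forgetting $z_2,\dots,z_n$ gives a surjection
\[
p\colon G\to\Gamma .
\]
By the Fadell--Neuwirth fibrations, its kernel $N$ is an iterated extension of $n-1$ finitely generated free groups. So $N$ and $G$ have finite classifying spaces of dimensions $n-1$ and $n+1$ respectively.

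A \emph{disc} always contains at least two marked points. A \emph{witness} is the complement in $\Sigma$ of a possibly empty union of disjoint discs. Any two systems of disjoint discs enclosing the same sets of marked points differ by an isotopy of $S$, hence by an element of $G$. So there are finitely many $G$--orbits of witnesses. The witnesses of least complexity are the complements of full discs. The boundaries of two distinct full discs always intersect.

\subsection{Subsurface projection}
Fix a marking of $\Sigma$. For a subsurface $V$, possibly an annulus, let $\calC(V)$ be its curve graph, which is hyperbolic \cite{MM1}. Let $d_V(x,y)$ be the distance in $\calC(V)$ between the projections of the images of the marking under $x$ and $y$. We use the following facts. The first three are from \cite{MM2} and the last is from \cite{BM}.

\begin{itemize}
\item[(P1)] The projections are coarsely Lipschitz, uniformly in $V$. Disjoint curves that cut $V$ have uniformly close projections.
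\item[(P2)] Let $V\subsetneq U$. If every vertex of a geodesic in $\calC(U)$ between the projections of $x$ and $y$ cuts $V$, then $d_V(x,y)=O(1)$.
\item[(P3)] There is $A_0$ such that, for each $x$, only finitely many $V$ have $d_V(1,x)\geq A_0$. For each $A$, only finitely many $x$ have $d_V(1,x)\leq A$ for all $V$.
\item[(P4)] Let $\calM(D)$ be the marking graph of a disc $D$ with $m$ marked points (a point if $m=2$). A normed space with a bi-Lipschitz embedding in an asymptotic cone of $\calM(D)$ has dimension at most $m-2$.
\end{itemize}

For a witness $U$ with complementary discs $D_i$, put
\[
\calM^\perp_U=\prod_i \calC(\partial D_i)\times\calM(D_i).
\]
Subsurface projection gives a coarsely Lipschitz map $G\to\calM_U^\perp$, equivariant under the stabilizer of $U$. Write $d_U^\perp(x,y)$ for the distance between the images of $x$ and $y$. The group $B_U<G$ of pure braids supported in the discs acts properly and coboundedly on $\calM_U^\perp$. For a full disc $D$ we abbreviate $\calM^\perp_{\Sigma-D}$ to $\calM_D$.

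\begin{lemma}\label{Lem:Product}
The map $p$ and subsurface projection give a uniform quasi-isometry $Z_D\to\H\times\calM_D$, where $Z_D$ has the metric restricted from $G$.
\end{lemma}

\begin{proof}
We may take $D=D_0$. The map $p$ sends the group $Z_{D_0}$ onto $\Gamma$, with kernel $B_{\Sigma-D_0}$. So $Z_{D_0}$ acts properly and coboundedly on $\H\times\calM_{D_0}$, and our map is a quasi-isometry for a word metric on $Z_{D_0}$. It is coarsely Lipschitz on all of $G$, so $Z_{D_0}$ is undistorted.
\end{proof}

The space $\calM_D$ is quasi-isometric to the pure braid group of the disc, which has a finite classifying space of dimension $n-1$. Twisting about $n-1$ nested curves gives a uniformly quasi-isometrically embedded $\R^{n-1}$ through each of its points.

\subsection{The graph of nonseparating curves}
Let $\calN$ be the graph whose vertices are the nonseparating curves of $\Sigma$, with edges for disjointness. The witnesses are exactly the subsurfaces cut by every vertex of $\calN$, and no two of them are disjoint. By Vokes \cite{Vo}, $\calN$ is hierarchically hyperbolic with respect to projections to witnesses, and it is Gromov hyperbolic. Moreover, for every large threshold $A$ there is $C$ with
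\begin{equation}\label{Eq:Distance}
d_\calN(u,v)\leq C+C\sum_{U:\ d_U(u,v)\geq A}d_U(u,v),
\end{equation}
the sum being over witnesses. Any two vertices are joined by a uniform quasi-geodesic whose projection to every witness is a uniform unparametrized quasi-geodesic \cite[Theorem 4.4]{BHS}. By the Morse lemma, a geodesic $[u,v]$ in $\calN$ therefore projects uniformly close to a geodesic between the projections of $u$ and $v$.

The same holds for the graph $\calN_*$ of nonseparating curves of $S_*$. Its only witness is $S_*$, so it is quasi-isometric to $\calC(S_*)$.

For a witness $U$, let $\calN_U\subset\calN$ be spanned by the curves in $U$. Forgetting all but one marked point in each complementary disc gives a $1$--Lipschitz retraction of $\calN$ onto $\calN_U$. Hence the $\calN_U$ are isometrically embedded, and uniformly quasiconvex. For a full disc we write $\calN_D=\calN_{\Sigma-D}$. The forgetful map $\calN\to\calN_*$ is $1$--Lipschitz and restricts to an isomorphism on each $\calN_D$.

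Fix $c_0\in\calN_{D_0}$ and define
\[
\pi\colon G\to\calN,\qquad \pi(x)=xc_0.
\]
Then $\pi(Z_D)\subset\calN_D$, and the image of $\pi(x)$ in $\calN_*$ is the translate by $p(x)$ of the image of $c_0$.

\begin{lemma}\label{Lem:N}
\begin{enumerate}
\item There is $C_1$ such that, for every witness $U$ with $d_U(u,v)$ large, a geodesic $[u,v]$ has a subsegment of length at least $d_U(u,v)/C_1-C_1$ within distance $C_1$ of $\calN_U$.
\item For every $r$, the $r$--neighborhoods of $\calN_D$ and $\calN_{D'}$ intersect in a set of diameter bounded in terms of $r$, for all full discs $D\neq D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta(u)$ be a point of $\calN_U$ nearest to $u$. Choose $u'\in\calN_U$ with $d_U(u,u')=O(1)$. The geodesic $[u,u']$ passes uniformly close to $\eta(u)$, and its projection to $\calC(U)$ has uniformly bounded diameter. So $d_U(u,\eta(u))=O(1)$. By (P1), the distance from $\eta(u)$ to $\eta(v)$ is at least linear in $d_U(u,v)$. Part (1) follows from hyperbolicity.

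For (2), the projection to $\calC(\Sigma-D)$ is coarsely Lipschitz on $\calN$ and is a quasi-isometry on $\calN_D$. It is uniformly bounded on $\calN_{D'}$, because $\partial D'$ cuts $\Sigma-D$ and is disjoint from every curve in $\calN_{D'}$.
\end{proof}

\section{Flats make no progress}\label{Sec:Flats}

We first show that two paths making the same progress in a witness pass through a common bottleneck. The idea comes from the divergence estimates of Behrstock \cite{Be} and Sisto \cite{Si}. We need the estimate in the metric of $G$.

\begin{lemma}\label{Lem:Bottleneck}
For a witness $U$ and $\kappa,c>0$ there is $C$ such that the following holds. Let $(a_t)$ and $(a'_t)$, $0\leq t\leq T$, be $\kappa$--paths in $G$ with $T\geq C$ and
\[
d_U(a_0,a_T)\geq cT,\qquad d_U(a_0,a_0')\leq \frac{cT}{10},\qquad d_U(a_T,a'_T)\leq \frac{cT}{10}.
\]
Then there are points $a$ and $a'$, one on each path, with
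\[
d_U(a,a')\leq C\qquad\text{and}\qquad d(a,a')\leq C\,d^\perp_U(a,a')+C.
\]
\end{lemma}

\begin{proof}
In this proof, bounded means bounded in terms of $U$, $\kappa$ and $c$. Let $\ell$ be a geodesic in $\calC(U)$ between the projections of $a_0$ and $a_T$. The \emph{position} of an element of $G$ is the nearest point of $\ell$ to its projection. Along either path, the position changes by a bounded amount at each step. Fix $J$ large compared with this amount and with $A_0$. Mark at least $cT/3J$ consecutive windows of length $J$ in the middle half of $\ell$.

For each path and each window, consider the time between first reaching the beginning of the window and first reaching its end. These times add up to at most $T$, so they exceed $7J/c$ for fewer than half of the windows. Choose a window that both paths cross in time at most $7J/c$. Let $a,b$ and $a',b'$ be the corresponding points of the two paths. Then $d(a,b)$ and $d(a',b')$ are bounded.

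In $\calC(U)$, the geodesics $[a,b]$ and $[a',b']$ have bounded length and pass near the window. So $d_U(a,a')$ is bounded. The geodesics $[a,a']$ and $[b,b']$ project near opposite ends of the window, so they are at least $3$ apart. Hence, for $V\subsetneq U$, all the vertices of one of them cut $V$. By (P2), one of $d_V(a,a')$ and $d_V(b,b')$ is bounded. By (P1), $d_V(a,a')$ is bounded in both cases.

Since $d_U(a,b)\geq A_0$ and $d(a,b)$ is bounded, (P3) confines $a^{-1}U$ to a finite set. So $a$ is a bounded distance from the stabilizer of $U$ in $G$, and so is $a'$. For the second inequality we may thus assume that both stabilize $U$. Put $x=a^{-1}a'$. Choose $\beta\in B_U$ with $d^\perp_U(\beta,x)$ bounded and with word length at most linear in $d_U^\perp(a,a')$.

All the projections $d_V(1,\beta^{-1}x)$ are bounded. For $V\subseteq U$ this was shown above, since $\beta$ is supported outside $U$. For $V$ in a complementary disc, or an annulus about its boundary, it follows from the choice of $\beta$. Any other $V$ is cut by $\partial U$, which $\beta^{-1}x$ preserves. By (P3), $\beta^{-1}x$ lies in a finite subset of $G$. This gives the second inequality.
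\end{proof}

The next theorem plays the role of the rank argument in \cite[\S3]{EMR}.

\begin{theorem}\label{Thm:Flats}
For all $\kappa,\epsilon>0$ there is $L$ such that the following holds. Let $h\colon\R^n\to G$ be a $\kappa$--quasi-isometric embedding, and let $U$ be a witness that is not the complement of a full disc. Then, for all $u,v\in\R^n$,
\[
d_U\big(h(u),h(v)\big)\leq\epsilon|u-v|+L.
\]
\end{theorem}

\begin{proof}
As there are finitely many orbits of witnesses, we may fix $U$. Suppose the conclusion fails for a sequence of embeddings and pairs of points. The distances between these pairs tend to infinity. Pull back to $\R^n$ the metric of $\calC(U)$ and the metric of each factor of $\calM_U^\perp$, and rescale by these distances. A subsequence converges to finitely many Lipschitz pseudo-metrics on $\R^n$. The one coming from $\calC(U)$ is not identically zero.

By Kirchheim's theorem \cite{Ki}, at almost every point the blow-ups of a Lipschitz pseudo-metric on $\R^n$ converge to a seminorm. If this seminorm vanishes almost everywhere, then the pseudo-metric vanishes. Blow up at a suitable point and take a diagonal sequence. We obtain $\kappa$--quasi-isometric embeddings $h_i$, scales $\lambda_i\to\infty$ and a nonzero seminorm with
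\[
\frac1{\lambda_i}\,d_U\big(h_i(\lambda_iu),h_i(\lambda_iv)\big)\longrightarrow\|u-v\|_U
\]
uniformly on compact sets. The same convergence holds, with its own seminorm, for each factor of $\calM^\perp_U$.

We count the codimensions of the kernels. For $\|\cdot\|_U$ it is $1$, since $\calC(U)$ is hyperbolic. By (P4), a complementary disc with $m$ marked points contributes at most $m-1$, including its boundary annulus. As $U$ is not the complement of a full disc, the discs contribute at most $n-2$ in total. So some unit vector $v$ lies in all the kernels.

Choose a unit vector $e$ with $\|e\|_U>0$. For large $i$, Lemma~\ref{Lem:Bottleneck} applies, with constants independent of $i$, to
\[
a_t=h_i(te),\qquad a'_t=h_i(te+\lambda_iv),\qquad 0\leq t\leq\lambda_i.
\]
Let $a_t$ and $a'_{t'}$ be the points it provides. Since $d_U(a_t,a'_{t'})$ is bounded, $|t-t'|=o(\lambda_i)$. Hence $d_U^\perp(a_t,a'_{t'})=o(\lambda_i)$, and so $d(a_t,a'_{t'})=o(\lambda_i)$. But these are the images of two points at distance $(1+o(1))\lambda_i$. This is a contradiction.
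\end{proof}

\begin{corollary}\label{Cor:Rays}
Let $W\subset G$ be quasi-isometric to $M$. Let $x_0,x_1,\dots$ be a sequence in $W$ with bounded steps whose image under $\pi$ is a quasi-geodesic ray. Then geodesics $[\pi x_k,\pi x_l]$ contain arbitrarily long subsegments, each within distance $C_1$ of some $\calN_D$.
\end{corollary}

\begin{proof}
By \eqref{Eq:Distance}, the numbers $d_U(x_k,x_l)$ are unbounded as $k$, $l$ and the witness $U$ vary. Let $m$ be the least complexity of witnesses for which they are unbounded. If $m$ is the complexity of the complement of a full disc, we are done by Lemma~\ref{Lem:N}(1).

Otherwise, Lemma~\ref{Lem:N}(1) and the Morse lemma give witnesses $U_i$ of complexity $m$ and indices with $l_i-k_i\to\infty$, such that $\pi x_{k_i}$ and $\pi x_{l_i}$ are a bounded distance from $\calN_{U_i}$. These two points have bounded projection distance in every witness $V\neq U_i$. If $V\subsetneq U_i$, this holds by the choice of $m$. If not, it holds because $\partial U_i$ cuts $V$. By \eqref{Eq:Distance}, $d_{U_i}(x_{k_i},x_{l_i})$ is at least linear in $l_i-k_i$, hence in $d(x_{k_i},x_{l_i})$. Any two points of $M$ lie in a common isometric copy of $\R^n$, so this contradicts Theorem~\ref{Thm:Flats}.
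\end{proof}

\section{Local splitting theorem}\label{Sec:Splitting}

Let $\pr\colon M\to\H$ be the projection. We call its fibers \emph{vertical flats}. All homology has coefficients in $\F_2$. A locally finite cycle of top dimension in a cell complex is a set of cells, and its \emph{support} is their union.

\begin{lemma}\label{Lem:Support}
Let $X$ be a contractible, locally finite polyhedral complex of dimension $n+1$ with cocompact automorphism group. For every $\kappa$--quasi-isometric embedding $h\colon M\to X$ there is a locally finite $(n+1)$--cycle whose support is at uniformly bounded Hausdorff distance from $h(M)$.
\end{lemma}

\begin{proof}
Both spaces are uniformly contractible. After moving $h$ a uniform amount we may therefore assume it is continuous. Let $Y$ be the union of the closed cells meeting $h(M)$. In the same way we get a continuous proper map $\bar h\colon Y\to M$ that is a uniform coarse inverse of $h$. Then $\bar hh$ is properly homotopic to the identity.

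As $Y$ has no cells of dimension $n+2$, the class $h_*[M]$ is a single locally finite cycle $z$ in $Y$. Since $\bar h_*z=[M]$, the map $\bar h$ sends the support of $z$ onto $M$. So this support is uniformly dense in $Y$.
\end{proof}

The next proof follows the pattern of \cite[\S4]{EMR} and \cite{KKL}: we split the map in asymptotic cones and then remove the error with the Morse lemma.

\begin{proposition}\label{Prop:Splitting}
For all $\kappa,r$ there is $\kappa_1$ such that the following holds. If $h\colon M\to G$ is a $\kappa$--quasi-isometric embedding with image within distance $r$ of some $Z_D$, then $ph(M)$ is $\kappa_1$--dense in $\H$ and, for all $a,b\in M$,
\begin{equation}\label{Eq:Split}
\kappa_1^{-1}d_\H(\pr a,\pr b)-\kappa_1\leq d_\H\big(ph(a),ph(b)\big)\leq\kappa_1d_\H(\pr a,\pr b)+\kappa_1 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Product} we may regard $h$ as a map to $\H\times X'$, with first coordinate $ph$. Here $X'$ is a fixed contractible $(n-1)$--complex with a cocompact group action. Triangulate $\H$ equivariantly. The product of an edge of $\H$ with a top cell of $X'$ is a face of exactly two top cells. So the support of any $(n+1)$--cycle has the form $\H\times F$. By Lemma~\ref{Lem:Support}, $h$ is uniformly close to a quasi-isometry onto such a set. In particular $ph(M)$ is uniformly dense.

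Take any sequence of such maps, with any base points and any scales tending to infinity. The ultralimit is a bi-Lipschitz homeomorphism
\[
h_\omega\colon T\times\R^{n-1}\to T'\times F_\omega ,
\]
where $T$ and $T'$ are asymptotic cones of $\H$. These are $\R$--trees that branch at every point, and no ball in them is separable. The space $F_\omega$ is connected. For $b\in T'$ let $A_b=h_\omega^{-1}(\{b\}\times F_\omega)$.

\subsection*{Claim} Each $A_b$ is a vertical flat.

\begin{proof}[Proof of Claim]\renewcommand{\qedsymbol}{$\blacksquare$}
Suppose two points of $A_b$ have distinct projections to $T$, and choose $y\in T$ strictly between them. For every $b'$ near $b$, the connected set $A_{b'}$ has points on two sides of $\{y\}\times\R^{n-1}$, so it meets this flat. Then a continuous image of $\R^{n-1}$ contains a ball in $T'$, which is impossible. So $A_b$ lies in a vertical flat. It disconnects $T\times\R^{n-1}$, and no proper subset of a vertical flat does.
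\end{proof}

For $s\in\R^{n-1}$ define $q_s\colon\H\to\H$ by $q_s(y)=ph(y,s)$. These maps are uniformly coarsely Lipschitz. If they were not uniform quasi-isometric embeddings, we could find a sequence of maps and pairs $y,y'$ with $d_\H(y,y')\to\infty$ and $d_\H(q_sy,q_sy')=o(d_\H(y,y'))$. In the ultralimit, some $A_b$ would meet two vertical flats, contrary to the claim.

For a given $h$, the maps $q_s$ are at finite distance from one another, so they have the same boundary values. Every point of $\H$ is the center of an ideal triangle. By the Morse lemma, the $q_s$ are therefore uniformly close to one another. This proves \eqref{Eq:Split}.
\end{proof}

\begin{theorem}\label{Thm:Local}
For all $\kappa,r$ there is $\kappa_1$, and for every $\rho$ there is then $\rho'$, such that the following holds. Let $h\colon M\to G$ be a $\kappa$--quasi-isometric embedding that maps $B(o,\rho')$ within distance $r$ of some $Z_D$. Then \eqref{Eq:Split} holds for all $a,b\in B(o,\rho)$.
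\end{theorem}

\begin{proof}
Take a sequence of counterexamples with $\rho$ fixed and $\rho'\to\infty$. Using isometries of $M$ and left translations of $G$, we may assume that $o$ is fixed, $D=D_0$ and $d(1,h(o))\leq r$. A pointwise ultralimit satisfies the hypotheses of Proposition~\ref{Prop:Splitting}. This is a contradiction if $\kappa_1$ exceeds the constant of that proposition by a suitable uniform amount.
\end{proof}

\section{Product regions are preserved}\label{Sec:Regions}

\subsection*{Paths can be lifted}
The group $\Gamma$ contains independent pseudo-Anosov elements of $\Mod(S_*)$ \cite{Kr}. Taking high powers, we fix $\gamma_1,\gamma_2\in\Gamma$ freely generating a group whose orbit map to $\calN_*$ is a quasi-isometric embedding. We call $\gamma_1^{\pm1}$ and $\gamma_2^{\pm1}$ the \emph{letters}.

\begin{definition}
A \emph{sheet}, with constants $\kappa$ and $R$, is a subset $W\subset G$ such that
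\begin{enumerate}
\item there is a $\kappa$--quasi-isometry $h\colon M\to W$;
\item for every $x\in W$ and every letter $\gamma$ there is $x'\in W$ with $d(x,x')\leq R$ and $p(x')=p(x)\gamma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem:Sheet}
The image of a quasi-isometric embedding $M\to G$ is at uniformly bounded Hausdorff distance from a sheet with uniform constants.
\end{lemma}

\begin{proof}
Let $X$ be the universal cover of a finite $(n+1)$--dimensional classifying space for $G$, and let $z$ be the cycle given by Lemma~\ref{Lem:Support}. Both $N$ and $\Gamma$ are duality groups, and the dualizing module of an extension is the tensor product of those of the kernel and the quotient \cite{BE}. Thus
\[
H^{n+1}_c(X)=H^{n+1}(G;\F_2G)\cong H^2(\Gamma;\F_2\Gamma)\otimes H^{n-1}(N;\F_2N).
\]
The first factor is $\F_2$. So $H^{n+1}_c(X)$ is finitely generated as a module over $N$.

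Each top cell of $X$ defines a class in $H^{n+1}_c(X)$, and these classes span. Choose top cells $\sigma_1,\dots,\sigma_k$ that generate over $N$ and represent all $G$--orbits of top cells. Let $W$ be the set of $x\in G$ such that some $x\sigma_i$ belongs to $z$. This is uniformly close to the support of $z$, so (1) holds.

For each letter $\gamma$ fix $s\in G$ with $p(s)=\gamma$. In $H_c^{n+1}(X)$, write $s^{-1}\sigma_i$ as a finite sum of classes $\nu\sigma_j$ with $\nu\in N$. Then $x\sigma_i$ is the sum of the classes $xs\nu\sigma_j$. The cycle $z$ is a linear functional on $H^{n+1}_c(X)$. If it is nonzero on $x\sigma_i$, it is nonzero on one of these terms. So some $xs\nu$ lies in $W$, which proves (2).
\end{proof}

Fix the constants $\kappa$ and $R$ for the rest of this section. The sheets containing $1$ form a compact set under pointwise convergence. Indeed (2) is a closed condition, and for (1) we can take a pointwise ultralimit of the maps $h$.

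A \emph{lifted ray} is an $R$--path $x_0,x_1,\dots$ in $W$ such that the elements $p(x_k)^{-1}p(x_{k+1})$ spell a reduced word in the letters. Every infinite reduced word can be lifted from every point of $W$. The images of a lifted ray in $\calN_*$, in $\calN$ and in $\H$ are uniform quasi-geodesics. So are the images of the union of two lifted rays that start at the same point with different letters. The \emph{endpoint} of a lifted ray is its limit in $\partial\calN$. We write $(\cdot\,|\,\cdot)_u$ for the Gromov product in $\calN$.

\begin{lemma}\label{Lem:Escape}
There is a uniform $C_2$ such that the following holds. If $y\in W$ and $d_\calN(\pi y,\calN_D)>C_2$, then there are two lifted rays from $y$ whose endpoints $\xi_1,\xi_2$ lie outside $\partial\calN_D$ and satisfy $(\xi_1|\xi_2)_{\pi y}\leq C_2$. The nearest point projections of these rays to $\calN_D$ have diameter at most $C_2$.
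\end{lemma}

\begin{proof}
Take four lifted rays from $y$ with different first letters. Their Gromov products at $\pi y$ are uniformly bounded. So at most one of them follows a shortest geodesic from $\pi y$ to $\calN_D$ for more than a uniform distance. If $C_2$ is large, the others stay far from the quasiconvex set $\calN_D$, and have uniformly bounded projection to it.
\end{proof}

\subsection*{Regular points}
Let $R_0=\max(R,2\kappa)$, so that any two points of $W$ are joined by an $R_0$--path in $W$. Choose $R_1$ so large that, for all $x\in W$, the diameter of $\pi\big(W\cap B(x,R_1-R_0)\big)$ exceeds the bound of Lemma~\ref{Lem:N}(2) for $r=C_2$. Lifted rays show that a uniform $R_1$ will do.

\begin{definition}
A point $x\in W$ is \emph{regular, with disc $D$}, if $\pi\big(W\cap B(x,R_1)\big)$ lies within distance $C_2$ of $\calN_D$. If there is no such full disc, $x$ is \emph{singular}.
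\end{definition}

By the choice of $R_1$, the disc of a regular point is unique, and two regular points at distance at most $R_0$ have the same disc. Whether $x$ is regular depends only on the finite set $x^{-1}W\cap B(1,R_1)$, and so does $x^{-1}D$. Hence there is a uniform $r_0$ such that
\begin{equation}\label{Eq:Regular}
d(x,Z_D)\leq r_0\quad\text{for every regular point $x$ with disc $D$.}
\end{equation}
Our goal is to show that there are no singular points. Let $\Theta\subset\partial\calN$ be the set of limits of sequences $\pi(x_j)$ with $x_j\in W$ singular.

\subsection*{The splitting can be continued}
The next proof combines continuation of the local splitting with anchoring at infinity, as in \cite[\S5, \S7]{EMR}.

\begin{proposition}\label{Prop:Continuation}
For every sheet there is a full disc $D_*$ such that every endpoint of a lifted ray lies in $\Theta\cup\partial\calN_{D_*}$.
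\end{proposition}

\begin{proof}
Let $(x_k)$ be a lifted ray with endpoint $\xi\notin\Theta$. If there is none, any $D_*$ will do. Choose a neighborhood $\mathcal H$ of $\xi$ in $\calN\cup\partial\calN$ that contains the image of no singular point. A tail of the ray consists of regular points, all with the same disc $D$. So $\xi\in\partial\calN_D$. Let $\Omega\subset W$ be the set of regular points with disc $D$.

\subsection*{Claim} There is a vertical flat $V\subset M$ such that $h(V)\subset\Omega$ and $ph(V)$ is bounded.

\begin{proof}[Proof of Claim]\renewcommand{\qedsymbol}{$\blacksquare$}
We will use large uniform constants $\rho$ and $E$, specified below. Let $\rho'$ be given by Theorem~\ref{Thm:Local} for $\rho$ and $r=r_0$.

Let $Y$ be the union of three lifted rays from $x_k$ that have different first letters and extend $x_0,\dots,x_k$ to lifted rays. If $k$ is large, a neighborhood of $\pi(Y)$ of any prescribed radius lies in $\mathcal H$. In particular $Y\subset\Omega$. Define
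\[
Y^*=\{x\in\Omega\mid d_\H(p(x),p(Y))\leq E\}.
\]
The set $\pi(\Omega)$ is uniformly close to $\calN_D$, on which the forgetful map is an isometry. So $\pi(Y^*)$ lies within a distance of $\pi(Y)$ that is bounded in terms of $E$. Therefore, for $k$ large,
\begin{equation}\label{Eq:Deep}
h(a)\in Y^*\quad\Longrightarrow\quad h\big(B(a,\rho'+1)\big)\subset\Omega .
\end{equation}
Indeed, all points of this image are regular, and they are joined to $h(a)$ by $R_0$--paths within the image.

Replace each point of $Y$ by an approximate preimage under $h$, to get a tripod $Y_0\subset M$. Let $Y_v$ be its translate by $v\in\R^{n-1}$. We show that $h(Y_v)\subset Y^*$ for all $v$. This holds for $v=0$. Assume it for $v$, and let $|v'-v|\leq1$. By \eqref{Eq:Regular} and \eqref{Eq:Deep}, the estimate \eqref{Eq:Split} holds on the ball of radius $\rho$ about each point of $Y_0$ and of $Y_{v'}$.

Let $\sigma$ be one of the three bi-infinite paths in $Y_0$, and let $\sigma'$ be its translate by $v'$. The path $ph(\sigma)$ is a uniform quasi-geodesic, and $\pr\sigma=\pr\sigma'$. Applying \eqref{Eq:Split} twice, $ph(\sigma')$ is a local quasi-geodesic on a scale comparable to $\rho$, with constants independent of $\rho$. Choose $\rho$ so large that it is then a uniform global quasi-geodesic in $\H$. It is at finite distance from $ph(\sigma)$, hence at uniformly bounded distance. Choose $E$ larger than this bound by a uniform amount. Neither choice depends on $v'$, and we get $h(Y_{v'})\subset Y^*$.

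The centers of the tripods $Y_v$ form a vertical flat $V$. Each point of $ph(V)$ is within $E$ of all three quasi-geodesics in $p(Y)$, so $ph(V)$ is bounded.
\end{proof}

It remains to see that $D$ does not depend on $\xi$. Suppose another endpoint gives $D'\neq D$ and a vertical flat $V'$. Since $V$ and $V'$ are at finite Hausdorff distance, $h(V)$ lies in a bounded neighborhood of $Z_{D'}$. The curve $\partial D'$ crosses $\partial D$, so $h(V)$ has bounded projection to $\calC(\partial D)$. It also lies near $Z_D$ and has bounded projection to $\H$. By Lemma~\ref{Lem:Product}, $V=\R^{n-1}$ embeds quasi-isometrically in $\calM(D)$. This contradicts (P4).
\end{proof}

\subsection*{Singular points propagate}

\begin{proposition}\label{Prop:Propagate}
There is a uniform $C_3$, and for every $E$ there is $R_2$, such that the following holds. If $x$ is a singular point of a sheet $W$, then there are singular points $x_1,x_2\in W\cap B(x,R_2)$ with $(\pi x_1|\pi x_2)_{\pi x}\leq C_3$ and such that, for $i=1,2$,
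\begin{equation}\label{Eq:Bent}
d_\calN(\pi x,\pi x_i)\geq E,\quad\text{and no $\calN_D$ is within $E$ of both $\pi x$ and $\pi x_i$.}
\end{equation}
\end{proposition}

\begin{proof}
Translate so that $x=1$. If $x_1,x_2$ work for one sheet, they work for all sheets that agree with it on a large enough ball. The sheets in which $1$ is singular form a compact set. So it is enough to find $x_1,x_2$ in each sheet, without the bound $R_2$.

Let $D_*$ be given by Proposition~\ref{Prop:Continuation}. Since $x$ is singular, there is $y\in W\cap B(x,R_1)$ with $d_\calN(\pi y,\calN_{D_*})>C_2$. Lemma~\ref{Lem:Escape} gives endpoints $\xi_1,\xi_2\notin\partial\calN_{D_*}$ whose Gromov product at $\pi x$ is uniformly bounded. Both lie in $\Theta$. So it suffices to show that any $\xi\in\Theta-\partial\calN_{D_*}$ is a limit of singular points satisfying \eqref{Eq:Bent}.

Suppose not. Then for each singular $x'$ with $\pi x'$ close enough to $\xi$, some $\calN_D$ is within $E$ of both $\pi x$ and $\pi x'$. The geodesics from $\pi x$ to two such points fellow travel for a long time. By quasiconvexity and Lemma~\ref{Lem:N}(2), after shrinking the neighborhood of $\xi$, the disc $D$ is the same for all of them. Thus $\xi\in\partial\calN_D$, and all singular points near $\xi$ map within $E$ of $\calN_D$.

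Take singular points $x'_j$ with $\pi x'_j\to\xi$. For each $j$ there is $y_j\in W\cap B(x'_j,R_1)$ with $d_\calN(\pi y_j,\calN_D)>C_2$. Lemma~\ref{Lem:Escape} gives a lifted ray from $y_j$ with endpoint $\zeta_j\notin\partial\calN_D$. The projection of this ray to $\calN_D$ is uniformly close to that of $\pi x'_j$, which tends to $\xi$. Hence $\zeta_j\to\xi$. The set $\partial\calN_{D_*}$ is closed and misses $\xi$, so $\zeta_j\in\Theta$ for large $j$. Singular points tending to such a $\zeta_j$ are near $\xi$ and arbitrarily far from $\calN_D$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Regions}]
By Lemma~\ref{Lem:Sheet} it is enough to consider a sheet $W$. Suppose it has a singular point $x_0$. Fix $E$ large compared with $C_1$, $C_3$ and the hyperbolicity constant of $\calN$. Define singular points $x_1,x_2,\dots$ by repeated use of Proposition~\ref{Prop:Propagate}. By hyperbolicity, at each step one of the two points offered satisfies
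\[
(\pi x_{j-1}|\pi x_{j+1})_{\pi x_j}\leq C_3+O(1),
\]
and we choose that one.

The sequence $(x_j)$ is an $R_2$--path. Its consecutive points are at least $E$ apart in $\calN$, so its image is a quasi-geodesic ray. Moreover, each geodesic $[\pi x_k,\pi x_l]$ passes within $C_3+O(1)$ of the intermediate points, in order. By Corollary~\ref{Cor:Rays}, some $\calN_D$ is then within $C_1+C_3+O(1)$ of two consecutive points $\pi x_j$ and $\pi x_{j+1}$. This contradicts \eqref{Eq:Bent}.

So all points of $W$ are regular. Since $W$ is connected by $R_0$--paths, they all have the same disc. The theorem follows from \eqref{Eq:Regular}.
\end{proof}

\section{Simple closed geodesics}\label{Sec:Simple}

Fix a hyperbolic metric on $S$. In this section a \emph{line} is a lift to $\H$ of a simple closed geodesic, and $\calS$ is the set of lines. Distinct lines have no common endpoint. For a line $\ell$, let $t_\ell$ be a generator of its stabilizer in $\Gamma$. Homeomorphisms of $\partial\H$ act on geodesics through their endpoints.

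\begin{proposition}\label{Prop:Circle}
A homeomorphism $\psi$ of $\partial\H$ that permutes $\calS$ is the boundary map of an automorphism of $\Gamma$.
\end{proposition}

\begin{proof}
Let $\bar\calS$ be the closure of $\calS$ in the space of geodesics. Its elements project to simple geodesics of $S$. For distinct lines, write $\ell\sim\ell'$ if
\begin{itemize}
\item[(a)] some element of $\bar\calS$ joins an endpoint of $\ell$ to an endpoint of $\ell'$, and
\item[(b)] no element of $\bar\calS$ that shares an endpoint with $\ell$ crosses $\ell'$.
\end{itemize}
This relation is preserved by $\psi$.

\subsection*{Step 1} The equivalence relation generated by $\sim$ is that of being lifts of the same curve.

Let $\ell$ be a lift of $c$. A simple geodesic sharing an endpoint with $\ell$ either equals $\ell$ or spirals onto $c$, so it crosses no lift of $c$. Thus (b) holds whenever $\ell'$ is a lift of $c$.

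Suppose a line $m$ crosses $\ell$, and $\ell'$ is the next lift of $c$ that it crosses. Lift the Dehn twist about $c$ so as to fix the region between $\ell$ and $\ell'$. The images of $m$ under its powers converge to a geodesic as in (a). So $\ell\sim\ell'$. If $c$ and $e$ fill $S$, the union of their lifts is connected. Hence all lifts of $c$ are equivalent.

Conversely, suppose $\ell\sim\ell'$, where $\ell'$ is a lift of $e\neq c$. Let $\lambda$ be as in (a). It spirals onto both curves, so $c$ and $e$ are disjoint. It crosses no lift of $c$, so no lift of $c$ separates $\ell$ from $\ell'$. Let $m$ be a line very close to $\lambda$. Its projection to $\ell$ is longer than $c$. If it did not cross $\ell$, it would cross $t_\ell m$, which is impossible. So $m$ crosses $\ell$, and likewise it crosses $\ell'$. Going along $m$ from $\ell$, the next lift $\ell''$ of $c$ comes after $\ell'$. By the previous paragraph some element of $\bar\calS$ joins an endpoint of $\ell$ to an endpoint of $\ell''$. It crosses $\ell'$, contrary to (b).

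\subsection*{Step 2} By Step 1, $\psi$ induces a permutation of the simple closed curves of $S$, and it preserves disjointness in both directions. Such a permutation is induced by a homeomorphism of $S$ \cite{Iv,Lu}. After composing $\psi$ with the boundary map of an automorphism of $\Gamma$, we may assume that it preserves the set of lifts of each curve.

Let $\ell$ be a lift of a nonseparating curve $c$, and let $e$ meet $c$ once. The lifts of $e$ crossing $\psi\ell$ form a bi-infinite sequence. Both $\psi t_\ell\psi^{-1}$ and a suitable generator $t_{\psi\ell}$ shift it by one step in the same direction. So
\[
\tau=t_{\psi\ell}^{-1}\,\psi t_\ell\psi^{-1}
\]
fixes the four endpoints of two crossing lines, and it preserves the set of lifts of each curve.

Whenever $\tau$ fixes the endpoints of two crossing lines $\ell_1$ and $\ell_2$, it fixes those of every line crossing $\ell_1$. Indeed, it acts by a shift on the lifts of a given curve that cross $\ell_1$, and a nontrivial shift would carry them past the fixed endpoints of $\ell_2$. Propagating along chains of crossing lines, $\tau$ fixes the endpoints of all lifts of a filling pair. These are dense, so $\tau$ is the identity.

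The elements $t_\ell$ generate $\Gamma$, so $\psi\Gamma\psi^{-1}\subset\Gamma$. The same applies to $\psi^{-1}$. Thus $\psi$ normalizes $\Gamma$. It agrees with the boundary map of the resulting automorphism on attracting fixed points, hence everywhere.
\end{proof}

\section{Finding the mapping class}\label{Sec:End}

Let $f\colon G\to G$ be a $K$--quasi-isometry.

\begin{proposition}\label{Prop:Permute}
There are a permutation $\phi$ of the full discs and uniform quasi-isometries $\psi_D$ of $\H$ such that $f(Z_D)$ is at uniformly bounded Hausdorff distance from $Z_{\phi D}$, and
\[
d_\H\big(pf(x),\psi_D\,p(x)\big)=O(1)\qquad\text{for }x\in Z_D.
\]
\end{proposition}

\begin{proof}
Identify $Z_D$ with $\H\times\calM_D$. Each slice $\H\times\{m\}$ is a horizontal plane in a uniformly quasi-isometrically embedded copy of $M$. By Theorem~\ref{Thm:Regions} and Proposition~\ref{Prop:Splitting}, $f$ maps it uniformly close to some $Z_{D'}$, and $pf$ restricts on it to a uniform quasi-isometry onto $\H$. In particular its image under $\pi f$ is unbounded.

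Any two slices are at finite distance. So $D'$ is independent of $m$, by Lemma~\ref{Lem:N}(2), and the quasi-isometries are uniformly close to one another. This defines $\phi D$ and $\psi_D$. The same construction for a quasi-inverse of $f$ gives the inverses of $\phi$ and $\psi_D$, and the bound on the Hausdorff distance.
\end{proof}

\subsection*{Each product region gives a mapping class}
Below, an \emph{annulus} is essential in $S$ and contains all the marked points. Its \emph{core} is a generator of its fundamental group based at $z_1$, viewed in $\Gamma$. Every nontrivial simple element of $\Gamma$ is the core of an annulus containing any given full disc. Since $n\geq2$, an annulus contains more than one full disc. For full discs $D\neq D'$, let $I(D,D')$ be the intersection of their stabilizers in $G$.

\begin{lemma}\label{Lem:Annulus}
The group $p(I(D,D'))$ is nontrivial if and only if $D$ and $D'$ lie in a common annulus. In that case it has finite index in the group generated by the core.
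\end{lemma}

\begin{proof}
Put the boundaries in minimal position. Each arc of $\partial D'$ outside $D$ defines, on collapsing $D$, a nontrivial simple element of $\Gamma$ up to inversion. Any $x\in I(D,D')$ has a power that fixes all these arcs. This power of $p(x)$ commutes with the corresponding elements, which are primitive.

So if $p(x)\neq1$, all the arcs define the same element $a^{\pm1}$, and $p(x)\in\langle a\rangle$. The arcs are then parallel, and $D\cup D'$ lies in an annulus with core $a$. Conversely, if both discs lie in an annulus with core $a$, the product of opposite twists about its two boundary curves lies in $I(D,D')$ and maps to $a^{\pm1}$.
\end{proof}

The intersection of large neighborhoods of $Z_D$ and $Z_{D'}$ is at finite Hausdorff distance from $I(D,D')$, as for any two cosets in a group. So $f$ maps $I(D,D')$ to within finite Hausdorff distance of $I(\phi D,\phi D')$. By Lemma~\ref{Lem:Annulus}, applied to $f$ and to its quasi-inverse, the boundary map of $\psi_D$ permutes $\calS$. By Proposition~\ref{Prop:Circle} it comes from an element of $\operatorname{Aut}(\Gamma)=\Mod^\pm(S_*)$, which we again call $\psi_D$.

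Suppose $D\neq D'$ lie in an annulus with core $a$. The quasi-isometries $\psi_D$ and $\psi_{D'}$ are at finite distance on $\langle a\rangle$. A primitive element is determined by its attracting fixed point. Hence
\begin{equation}\label{Eq:Core}
\psi_D(a)=\psi_{D'}(a),\quad\text{and $\phi D$, $\phi D'$ lie in an annulus with this core.}
\end{equation}

\subsection*{The mapping classes agree}
The following lemma is an instance of Putman's method for proving connectivity \cite{Pu}.

\begin{lemma}\label{Lem:Chain}
Let $S'$ be $S$, or the complement of a nonseparating curve of $\Sigma$. Let $a_1,\dots,a_m$ be nontrivial simple loops in $S'$, meeting only at $z_1$, whose union is a spine of $S'$ or cuts it into a disc. Then any two full discs in $S'$ are joined by a chain of full discs in which consecutive terms lie in a common annulus in $S'$ with core conjugate to some $a_i$.
\end{lemma}

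\begin{proof}
Fix a full disc $D\subset S'$, and annuli $A_i\subset S'$ containing $D$ with cores $a_i$. By the Fadell--Neuwirth fibrations, $P_n(S')$ is generated by pushing single marked points around loops in $D$ and around the annuli $A_i$. It acts transitively on the full discs in $S'$. If $x\in P_n(S')$ and $\beta^{\pm1}$ is a generator supported in $A_i$, then $xD$ and $x\beta D$ both lie in $xA_i$.
\end{proof}

\begin{lemma}\label{Lem:Outer}
The image $\Psi_D$ of $\psi_D$ in $\operatorname{Out}(\Gamma)=\Mod^\pm(S)$ is independent of $D$.
\end{lemma}

\begin{proof}
The automorphism $\psi_D$ has the boundary map of a uniform quasi-isometry. So, after an inner automorphism, it sends a fixed generating set to elements of uniformly bounded length. Therefore the classes $\Psi_D$ lie in a finite set $\mathcal E$.

A nontrivial element of $\Mod^\pm(S)$ has nowhere dense fixed set in $\mathcal{PML}(S)$, except for the hyperelliptic involution in genus two. That involution reverses every nonseparating curve. Choose a pseudo-Anosov class whose attracting point is fixed by no other nontrivial element of $\mathcal E^{-1}\mathcal E$. Lift it to $\Mod(S_*)$, and apply a high power to a standard generating system of $\Gamma$. We get loops $a_1,\dots,a_{2\genus}$ such that, for each $i$, distinct elements of $\mathcal E$ send $a_i$ to distinct conjugacy classes.

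By \eqref{Eq:Core}, $\Psi_D=\Psi_{D'}$ whenever $D$ and $D'$ lie in an annulus with core conjugate to some $a_i$. Now apply Lemma~\ref{Lem:Chain}.
\end{proof}

\begin{proposition}\label{Prop:Class}
There is $\Phi_f\in\Mod^\pm(\Sigma)$ with $\Phi_fD=\phi D$ for every full disc $D$.
\end{proposition}

\begin{proof}
The forgetful map identifies both $\calN_D$ and $\calN_{\phi D}$ with $\calN_*$. So $\psi_D$ defines a bijection $\Phi_D\colon\calN_D\to\calN_{\phi D}$ that preserves intersection numbers. We claim that $\Phi_D(c)$ does not depend on the full disc $D$ disjoint from $c$.

By Lemma~\ref{Lem:Chain}, it is enough to compare two discs $D,D'$ lying in an annulus disjoint from $c$. Let $a$ be its core, and let $\bar c$ be the image of $c$ in $S_*$. By Lemma~\ref{Lem:Outer} and \eqref{Eq:Core}, $\psi_D^{-1}\psi_{D'}$ is an inner automorphism fixing $a$. So it is a power of the point-push along $a$, and it fixes $\bar c$. Thus $\psi_D(\bar c)=\psi_{D'}(\bar c)$, and this curve is disjoint from the loop $\psi_D(a)$. By \eqref{Eq:Core}, $\phi D$ and $\phi D'$ lie in an annulus with core $\psi_D(a)$. Hence $\psi_D(\bar c)$ is the image of a curve of $\Sigma$ disjoint from this annulus. That curve is both $\Phi_D(c)$ and $\Phi_{D'}(c)$, which proves the claim.

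Every nonseparating curve is disjoint from some full disc. So the maps $\Phi_D$ define a self-map of the set of nonseparating curves. It is a bijection, with inverse given by a quasi-inverse of $f$. Two curves that meet once have connected complement, so they are disjoint from a common full disc. Hence our bijection preserves intersection number one in both directions. By a theorem of Schmutz Schaller \cite{Sc}, any such bijection is induced by an element $\Phi_f\in\Mod^\pm(\Sigma)$. It maps $\calN_D$ onto $\calN_{\phi D}$, so $\Phi_fD=\phi D$ by Lemma~\ref{Lem:N}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Fix a full disc $D_1$ such that $\partial D_0$ and $\partial D_1$ fill $\Sigma$. The stabilizer of this pair in $\Mod^\pm(\Sigma)$ is finite.

Let $x\in G$ and $j\in\{0,1\}$. The point $x$ is uniformly close to $Z_{xD_j}$, so $f(x)$ is uniformly close to $Z_{\Phi_fxD_j}$. Only finitely many sets $Z_D$ meet a given ball about $1$. So the disc $f(x)^{-1}\Phi_fxD_j$ lies in a finite set depending only on $K$. Therefore
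\[
f(x)^{-1}\Phi_f\,x\in\calF
\]
for a finite set $\calF\subset\Mod^\pm(\Sigma)$ depending only on $K$. Taking $x=1$ gives $\Phi_f=f(1)\Phi$ with $\Phi\in\calF$. For general $x$ we get
\[
f(x)^{-1}\cdot f(1)\Phi x\Phi^{-1}\in\calF\calF^{-1}\cap G .
\]
The right side is a finite subset of $G$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Main}]
The map $x\mapsto f(1)\Phi x\Phi^{-1}$ is at bounded distance from conjugation by $f(1)\Phi$. So the homomorphism in (1) is onto. An element of its kernel moves each $Z_D$ a finite distance, so it fixes every full disc. The kernel is therefore a finite normal subgroup of $\Mod^\pm(\Sigma)$. For $\genus\geq2$ and $n\geq2$ such a subgroup is trivial.

For (2), a quasi-isometry $\Lambda\to G$ turns the left translations of $\Lambda$ into uniform quasi-isometries $f_\lambda$ of $G$. By (1) we get a homomorphism $\varrho\colon\Lambda\to\Mod^\pm(\Sigma)$, and Theorem~\ref{Thm:Main} gives $\varrho(\lambda)\in f_\lambda(1)\calF$ for a single finite set $\calF$. The map $\lambda\mapsto f_\lambda(1)$ is a quasi-isometry from $\Lambda$ to $G$. Hence $\varrho$ has finite kernel, its image meets finitely many cosets of $G$, and finitely many cosets of its image cover $G$. So $\varrho(\Lambda)\cap G$ has finite index in both $\varrho(\Lambda)$ and $G$.

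For (3), quasi-isometric groups have isomorphic quasi-isometry groups. The group $\Mod^\pm(\Sigma)$ has virtual cohomological dimension $4\genus-4+n$ \cite{Har} and maximal abelian rank $3\genus-3+n$ \cite{BLM}. These two numbers determine $\genus$ and $n$.
\end{proof}

\end{document}
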